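\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\ve}{\varepsilon}
\newcommand{\bo}{\mathbin{\bar\otimes}}
\newcommand{\WA}{\mathbf{WA}}
\newcommand{\PP}{\mathbf{PP}}
\newcommand{\Sm}{\mathbb S}
\newcommand{\U}{\mathcal U}

\begin{document}

\title[Tensor decompositions of group factors]{Tensor product decompositions of von Neumann algebras associated with weakly amenable, properly proximal groups}
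\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all tensor product decompositions of $L(\G)$ when $\G$ is an icc group that is weakly amenable and properly proximal. Up to amplification and unitary conjugacy, each of them comes from a direct product decomposition of $\G$. In particular, $L(\G)$ is prime if and only if $\G$ is directly indecomposable. The theorem involves no solidity or rank one assumption, and its hypotheses are stable under finite products, measure equivalence and W$^*$-equivalence. It applies, for instance, to all icc nonelementary CAT(0) cubical groups. We deduce that, for these groups, prime factorizations are unique and product decompositions are W$^*$-invariants.
\end{abstract}

\maketitle

\section{Introduction}

A II$_1$ factor is \emph{prime} if it is not a tensor product of two II$_1$ factors. The first examples, the factors of uncountable free groups, were found by Popa \cite{Po83}, and Ge \cite{Ge98} treated the countable free groups by means of free entropy. Ozawa \cite{Oz04} then proved that the factors of hyperbolic groups are solid, a property much stronger than primeness, and Ozawa and Popa \cite{OP04} used his method to prove the first unique prime factorization theorem.

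Deformation/rigidity theory provided a second approach. Popa \cite{Po07} derived the solidity of the free group factors from a spectral gap argument, and Peterson \cite{Pe09} proved primeness for icc groups with positive first $\ell^2$-Betti number. Chifan, Kida and Pant \cite{CKP16} combined deformations built from quasi-cocycles with an induction along a series of extensions. This gave primeness for surface braid groups and for mapping class groups of low genus. Recent results for relatively hyperbolic groups, based on relative solidity, appear in \cite{AACK25,CTY26}.

The negative curvature assumed in these primeness theorems prevents the group from being a direct product. Behind them lies a more basic question: \emph{is a direct product decomposition of $\G$ the only reason for $L(\G)$ not to be prime?} For amenable groups the answer is negative, by Connes' theorem \cite{Co76}. Positive answers were obtained by Chifan, de Santiago and Sinclair \cite{CdSS16} for groups W$^*$-equivalent to a product of hyperbolic groups, and by Drimbe, Hoff and Ioana \cite{DHI19} for groups measure equivalent to such a product. In both cases a product of rank one groups is given in advance, and relative solidity is used to locate the unknown tensor factors with respect to it.

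\subsection{Statements of main results}
We answer the question under two general hypotheses, neither of which refers to a decomposition into rank one pieces.

\begin{definition}
A countable group $\G$ belongs to $\WA\cap\PP$ if it satisfies the following conditions.

$\bullet$ $\WA$: $\G$ is \emph{weakly amenable} in the sense of Cowling and Haagerup \cite{CH89} (Section~\ref{sec:wa}).

$\bullet$ $\PP$: $\G$ is \emph{properly proximal} in the sense of Boutonnet, Ioana and Peterson \cite{BIP21} (Section~\ref{sec:pp}).
\end{definition}

This is the class for which uniqueness of Cartan subalgebras was proved in \cite{BIP21}. It is closed under finite direct products, measure equivalence and W$^*$-equivalence. As recalled in Section~\ref{sec:class}, it contains:
\begin{enumerate}
\item[a)] all nonelementary CAT(0) cubical groups;
\item[b)] all subgroups of finite products of hyperbolic groups whose coordinate projections are nonelementary;
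\item[c)] all weakly amenable groups that are acylindrically hyperbolic or have positive first $\ell^2$-Betti number;
\item[d)] all groups measure equivalent to a finite product of groups from a), b) and c).
\end{enumerate}

\begin{main}\label{A}
Let $\G\in\WA\cap\PP$ be icc, and suppose that $L(\G)=P_1\bo P_2$, where $P_1,P_2$ are {\rm II}$_1$ factors. Then there are a decomposition $\G=\G_1\times\G_2$, a decomposition $L(\G)=P_1^t\bo P_2^{1/t}$ for some $t>0$, and a unitary $u\in L(\G)$ such that
\[
P_1^t=uL(\G_1)u^*\qquad\text{and}\qquad P_2^{1/t}=uL(\G_2)u^*.
\]
In particular, $L(\G)$ is prime if and only if $\G$ is not a direct product of two nontrivial groups.
\end{main}

Theorem~\ref{A} contains the classification of tensor decompositions for groups measure equivalent to products of hyperbolic groups from \cite{DHI19}. To our knowledge, no earlier criterion covers all the groups in a), or all the groups in d).

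Weak amenability alone is not enough: the finitary alternating group is simple and amenable, and its factor is not prime. On the other hand, our method does not apply to groups that fail to be weakly amenable, such as $\mathrm{SL}_3(\mathbb Z)$, and we consider tensor decompositions rather than commuting pairs of finite index. So we do not settle \cite[Conjecture 8.2]{CKP16} in general.

The new step is the following theorem. Here $\Delta:L(\G)\to L(\G)\bo L(\G)$ is the comultiplication $\Delta(u_g)=u_g\otimes u_g$, and $\preceq$ denotes Popa's intertwining.

\begin{main}\label{B}
Let $\G\in\WA\cap\PP$ be icc, and suppose that $M=L(\G)=P\bo Q$, where $P,Q$ are {\rm II}$_1$ factors. Then $\Delta(Q)\preceq_{M\bo M}M\bo Q$.
\end{main}

Informally, the group elements that occur in the Fourier expansions of elements of $Q$ stay at bounded distance from $Q$. Once this is known, Theorem~\ref{A} follows from Ioana's ultrapower technique \cite{Io12}, a spectral gap argument, and a theorem from \cite{DHI19}.

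The proof of Theorem~\ref{B} goes as follows. Proper proximality lets us write suitable group unitaries $u_{s_i}$ as sums $A_i+B_i$, where $(A_i)$ is a row of small norm, $(B_i)$ is a column of small norm, and all entries commute with right translations modulo compact operators. We slice this identity along $Q$ and obtain a similar decomposition of a family of elements of $P$. Suppose now that unitaries $y_n\in Q$ violate Theorem~\ref{B}. Then the matrix coefficients of the slices are asymptotically right invariant on the Fourier supports of the $y_n$. A finitely supported Schur multiplier, provided by weak amenability, turns this entrywise information into an asymptotic commutation relation at the vectors $y_n$, and it increases row and column norms only by a fixed constant. Since $y_n$ commutes with $P$, the Cauchy--Schwarz inequality gives a contradiction.

Several ingredients come from earlier work. The comultiplication is used as in \cite{IPV13,CdSS16,DHI19}. Moving one tensor factor into a second copy of the algebra is the basic device of Isono and Marrakchi \cite{IM22}. Measuring nonamenability by row and column decompositions, and transporting these by completely bounded maps, is an idea of Haagerup and Pisier \cite{HP93,Pi95}. The use of weak amenability in rigidity arguments goes back to \cite{OP10,Oz12,PV14}, where it is applied to amenable subalgebras and their normalizers. No amenable subalgebra appears in our proof.

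Theorem~\ref{A} has the following consequences. The first extends the theorem of \cite{CdSS16} on products of hyperbolic groups, and the second extends unique prime factorization \cite{OP04}, to all of $\WA\cap\PP$.

\begin{maincor}\label{C}
Let $\G_1,\dots,\G_n\in\WA\cap\PP$ be icc, and put $\G=\G_1\times\dots\times\G_n$.
\begin{enumerate}
\item If $\Lambda$ is any countable group with $L(\Lambda)\cong L(\G)$, then $\Lambda=\Lambda_1\times\dots\times\Lambda_n$ with $L(\Lambda_i)\cong L(\G_i)^{t_i}$, where $t_1\cdots t_n=1$.
\item Suppose that each $\G_i$ is directly indecomposable and that $L(\G)\cong P_1\bo\cdots\bo P_m$ for {\rm II}$_1$ factors $P_j$. Then there are a partition of $\{1,\dots,n\}$ into nonempty sets $I_1,\dots,I_m$ and numbers $t_j>0$ with $t_1\cdots t_m=1$ such that $P_j^{t_j}\cong L(\prod_{i\in I_j}\G_i)$. If all $P_j$ are prime, then $m=n$ and each $I_j$ is a singleton.
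\end{enumerate}
\end{maincor}

\subsection{Notations}
Groups are countable, and tracial von Neumann algebras $(M,\tau)$ have separable predual. We write $(M)_1$ for the unit ball, $\U(M)$ for the unitary group, $E_B$ for the trace preserving conditional expectation onto $B\subset M$, and $\mathcal N_M(B)$ for the normalizer of $B$.

We regard $M$ as a subspace of $L^2(M)$, on which it acts by left multiplication. Right multiplication by $x$ is denoted by $R_x$. Inner products are linear in the first variable. The image of a vector $\xi$ under an operator $T$ is written $T(\xi)$.

For $M=L(\G)$, the canonical unitaries $u_g$ form an orthonormal basis of $L^2(M)=\ell^2(\G)$, and $\hat x(g)=\tau(xu_g^*)$ are the Fourier coefficients of $x$. The algebra $\ell^\infty(\G)$ acts diagonally in this basis. Thus $u_sfu_s^*=s\cdot f$, where $(s\cdot f)(g)=f(s^{-1}g)$. The centralizer of $\Sigma\subset\G$ is $C_\G(\Sigma)$.

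\section{Some Preliminaries on Intertwining Results}

\subsection{Popa's intertwining techniques}

\begin{theorem}[Popa, {\cite[Section 2]{Po06}}]\label{popa}
Let $A\subset 1_AM1_A$ and $B\subset M$ be von Neumann subalgebras, and let $\mathcal G\subset\U(A)$ be a group generating $A$. The following are equivalent.
\begin{enumerate}
\item There are $n\geq1$, a normal, possibly nonunital, $*$-homomorphism $\theta:A\to M_n(B)$ and a nonzero row $v=(v_1,\dots,v_n)$ with entries in $1_AM$ such that $xv=v\theta(x)$ for all $x\in A$.
\item No sequence $w_k\in\mathcal G$ satisfies $\|E_B(aw_kb)\|_2\to0$ for all $a,b\in M$.
\end{enumerate}
\end{theorem}

In this case we write $A\preceq_MB$. We write $A\preceq^s_MB$ if $Ap\preceq_MB$ for every nonzero projection $p\in A'\cap1_AM1_A$.

\begin{lem}\label{strong}
Let $M=P\bo Q$ with $P,Q$ factors. If $Q\preceq_MB$, then $Q\preceq^s_MB$.
\end{lem}

\begin{proof}
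Take $\theta,v$ as in Theorem~\ref{popa} and a nonzero projection $p\in Q'\cap M=P$. As $P$ is a factor, $puv\neq0$ for some $u\in\U(P)$. Then $puv$ and $xp\mapsto\theta(x)$ show that $Qp\preceq_MB$.
\end{proof}

\subsection{Tight subsets of tensor products}
The following standard reformulation of strong intertwining will be convenient. Let $\mathcal M=P\bo\mathcal Q$. We call a set $\mathcal X\subset\mathcal M$, bounded in operator norm, \emph{tight over $\mathcal Q$} if for every $\ve>0$ there is a finite dimensional subspace $V\subset L^2(P)$ such that every element of $\mathcal X$ is within $\|\cdot\|_2$-distance $\ve$ of $V\otimes L^2(\mathcal Q)$.

\begin{lem}\label{tight}
The following hold.
\begin{enumerate}
\item Finite sums of tight sets are tight. If $\mathcal X$ is tight and $a,b\in\mathcal M$, then $a\mathcal Xb$ is tight.
\item If $A\subset\mathcal M$ satisfies $A\preceq_{\mathcal M}\mathcal Q$ and $\mathcal N_{\mathcal M}(A)'\cap\mathcal M=\mathbb C$, then $(A)_1$ is tight.
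\item If a group $\mathcal G\subset\U(\mathcal M)$ is tight, then $\mathcal G''\preceq^s_{\mathcal M}\mathcal Q$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The assertion on sums is clear, and so is the second one when $a,b$ are algebraic tensors. The general case follows by approximating first $a$ and then $b$ in $\|\cdot\|_2$, since $\mathcal X$ is bounded in operator norm.

(2) Let $\mathcal I=\{a\in\mathcal M:(A)_1a\text{ is tight}\}$. By (1), $\mathcal I$ is a right ideal that is invariant under left multiplication by $\mathcal N_{\mathcal M}(A)$. It is $\|\cdot\|_2$-closed in $\mathcal M$. It is nonzero, because the entries of the row $v$ in Theorem~\ref{popa} satisfy $xv_i=\sum_jv_j\theta(x)_{ji}$. Hence its closure in $L^2(\mathcal M)$ is $zL^2(\mathcal M)$ for a nonzero projection $z\in\mathcal N_{\mathcal M}(A)'\cap\mathcal M$. Thus $z=1$ and $1\in\mathcal I$.

(3) Let $p\in\mathcal G'\cap\mathcal M$ be a nonzero projection. Since $\mathcal Gp$ is tight, there are $a_1,\dots,a_l\in P$, orthonormal in $L^2(P)$, with $\sum_i\|E_{\mathcal Q}(a_i^*wp)\|_2^2\geq\|p\|_2^2/2$ for all $w\in\mathcal G$. Theorem~\ref{popa} gives $\mathcal G''p\preceq_{\mathcal M}\mathcal Q$.
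\end{proof}

\subsection{From the comultiplication to subgroups}
We use two results from \cite{DHI19}. The first is a form of the ultrapower technique of \cite{Io12}.

\begin{theorem}[{\cite[Theorem 4.1]{DHI19}}]\label{ultra}
Let $M=L(\G)$ and let $A,B\subset M$ be von Neumann subalgebras with $\Delta(A)\preceq_{M\bo M}M\bo B$. Then there is a decreasing sequence of subgroups $\Sigma_k<\G$ such that $A\preceq_ML(\Sigma_k)$ for all $k$, and $B'\cap M\preceq_ML\big(\bigcup_kC_\G(\Sigma_k)\big)$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 6.1]{DHI19}}]\label{dhi}
Let $\G$ be icc and $M=L(\G)=P_1\bo P_2$, with $P_1,P_2$ {\rm II}$_1$ factors. Suppose that for $i=1,2$ there is a subgroup $\Sigma_i<\G$ with $P_i\preceq^s_ML(\Sigma_i)$ and $L(\Sigma_i)\preceq^s_MP_i$. Then there are decompositions $\G=\G_1\times\G_2$ and $M=P_1^t\bo P_2^{1/t}$, for some $t>0$, and a unitary $u\in M$ such that $P_1^t=uL(\G_1)u^*$ and $P_2^{1/t}=uL(\G_2)u^*$.
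\end{theorem}

The next proposition links these two theorems.

\begin{prop}\label{transfer}
Let $\G$ be icc and $M=L(\G)=P\bo Q$, with $P,Q$ {\rm II}$_1$ factors. Suppose that $P$ does not have property Gamma and that $\Delta(Q)\preceq_{M\bo M}M\bo Q$. Then there is a subgroup $\Sigma<\G$ with $Q\preceq^s_ML(\Sigma)$ and $L(\Sigma)\preceq^s_MQ$.
\end{prop}

\begin{proof}
Apply Theorem~\ref{ultra} with $A=B=Q$, and put $\Omega=\bigcup_kC_\G(\Sigma_k)$. Then $P\preceq_ML(\Omega)$, and $Q\preceq^s_ML(\Sigma_k)$ for all $k$ by Lemma~\ref{strong}.

\smallskip
\emph{Step 1: $L(\Sigma_k)\preceq_MQ$ for large $k$.}
Take $\theta:P\to M_n(L(\Omega))$ and a nonzero row $v$ with $xv=v\theta(x)$ for $x\in P$. Write $\tilde u_g=1_n\otimes u_g\in M_n(M)$ and $w_g=v\tilde u_gv^*=\sum_iv_iu_gv_i^*\in M$. For $x\in P$ we have $[x,w_g]=v[\theta(x),\tilde u_g]v^*$. The entries of $\theta(x)$ are $\|\cdot\|_2$-limits of elements of $\bigcup_kL(C_\G(\Sigma_k))$, so $\sup_{g\in\Sigma_k}\|[x,w_g]\|_2\to0$.

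Since $P$ does not have property Gamma, \cite[Theorem 2.1]{Co76} gives $x_1,\dots,x_r\in P$ and $\kappa>0$ with $\|\xi-\tau(\xi)\|_2^2\leq\kappa\sum_i\|[x_i,\xi]\|_2^2$ for all $\xi\in L^2(P)$. Tensoring with $L^2(Q)$, we obtain
\begin{equation}\label{gap}
\ve_k:=\sup_{g\in\Sigma_k}\|w_g-E_Q(w_g)\|_2\longrightarrow0.
\end{equation}

Fix $k$ with $L(\Sigma_k)\not\preceq_MQ$, and let $\delta>0$. By Theorem~\ref{popa} we can choose inductively $g_1,g_2,\ldots\in\Sigma_k$ with $\|E_Q(w_{g_i^{-1}g_j})\|_2\leq\delta$ whenever $i<j$. Let $\tau_n$ be the normalized trace of $M_n(M)$, and put $p=v^*v$ and $p_i=\tilde u_{g_i}p\tilde u_{g_i}^*$. Then $\|w_{g_i^{-1}g_j}\|_2^2=n\tau_n(p_ip_j)$. For every $l$ we have $\tau_n\big((\sum_{i\leq l}p_i)^2\big)\geq l^2\tau_n(p)^2$, so some pair $i<j$ satisfies $\tau_n(p_ip_j)\geq\tau_n(p)^2/2$. Therefore $\ve_k^2\geq n\tau_n(p)^2/2-\delta^2$. As $\delta$ is arbitrary, \eqref{gap} shows that this can happen for only finitely many $k$.

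\smallskip
\emph{Step 2: if $\Sigma<\G$ and $L(\Sigma)\preceq_MQ$, then $L(\Sigma)\preceq^s_MQ$.}
View $M\bo M$ as the tensor product of $1\otimes P$ and $M\bo Q$. The normalizer of $\Delta(Q)$ generates an algebra containing $\Delta(M)$, and $\Delta(M)'\cap(M\bo M)=\mathbb C$ because $\G$ is icc. By Lemma~\ref{tight}(2), $\Delta((Q)_1)$ is tight over $M\bo Q$.

Take $\theta:L(\Sigma)\to M_n(Q)$ and a nonzero row $v$ with $xv=v\theta(x)$. Choose $i$ and $h\in\G$ with $\hat v_i(h)\neq0$. Since $\Delta(u_gv_i)=\sum_j\Delta(v_j)\Delta(\theta(u_g)_{ji})$, the set $\{\Delta(u_gv_i):g\in\Sigma\}$ is tight over $M\bo Q$.

Pairing the first leg with $u_{gh}$ defines a contraction $L^2(M)\otimes L^2(M)\to L^2(M)$. It maps $\Delta(u_gv_i)$ to $\hat v_i(h)u_{gh}$, and it maps $L^2(M)\otimes V\otimes L^2(Q)$ into $V\otimes L^2(Q)$ for every $V\subset L^2(P)$. Hence $\{u_{gh}:g\in\Sigma\}$ is tight over $Q$. By Lemma~\ref{tight}(1) so is $\{u_g:g\in\Sigma\}$, and Lemma~\ref{tight}(3) completes Step 2.

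\smallskip
We may now take $\Sigma=\Sigma_k$ for any large $k$.
\end{proof}

\section{Class $\WA$}\label{sec:wa}

For $T\in\mathbb B(\ell^2(\G))$ and $t\in\G$, let $d_t^T\in\ell^\infty(\G)$ be the $t$-th diagonal of $T$:
\[
d_t^T(g)=\langle T(u_g),u_{tg}\rangle.
\]
A finitely supported function $\varphi:\G\to\mathbb C$ defines the Schur multiplier
\begin{equation}\label{schur}
\Phi_\varphi:\mathbb B(\ell^2(\G))\to\mathbb B(\ell^2(\G)),\qquad\Phi_\varphi(T)=\sum_{t\in\G}\varphi(t)\,u_t\,d_t^T.
\end{equation}
It multiplies the $(g,h)$ entry of $T$ by $\varphi(gh^{-1})$. For $x\in L(\G)$ we have $\Phi_\varphi(x)=\sum_t\varphi(t)\hat x(t)u_t\in L(\G)$.

\begin{definition}[\cite{CH89}; see {\cite[Section 12.3 and Appendix D]{BO08}}]\label{wa}
A group $\G$ belongs to $\WA$ if there are a constant $C$ and finitely supported functions $\varphi_l:\G\to\mathbb C$ such that $\varphi_l\to1$ pointwise and $\|\Phi_{\varphi_l}\|_{cb}\leq C$ for all $l$.
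\end{definition}

We use complete boundedness only on rows and columns. If $\|\Phi\|_{cb}\leq C$, then for every finite family of operators $(T_\lambda)$,
\begin{equation}\label{rc}
\begin{split}
\Big\|\sum_\lambda\Phi(T_\lambda)\Phi(T_\lambda)^*\Big\|&\leq C^2\Big\|\sum_\lambda T_\lambda T_\lambda^*\Big\|,\\
\Big\|\sum_\lambda\Phi(T_\lambda)^*\Phi(T_\lambda)\Big\|&\leq C^2\Big\|\sum_\lambda T_\lambda^*T_\lambda\Big\|.
\end{split}
\end{equation}

The class $\WA$ is closed under subgroups, finite direct products and W$^*$-equivalence \cite[Section 12.3]{BO08}, and under measure equivalence \cite{Jo15}. It contains the hyperbolic groups \cite{Oz08} and the groups acting properly on finite dimensional CAT(0) cube complexes \cite{GH10,Mi08}.

\section{Class $\PP$}\label{sec:pp}

Let $\Sm(\G)$ be the C$^*$-algebra of all $f\in\ell^\infty(\G)$ such that $f(gk)-f(g)\to0$ as $g\to\infty$, for every $k\in\G$. It is invariant under left translations. Each $f\in\Sm(\G)$ commutes with every $R_{u_k}$ modulo compact operators.

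\begin{definition}
A group $\G$ belongs to $\PP$ if $\Sm(\G)$ has no left invariant state.
\end{definition}

This is equivalent to the original definition of proper proximality \cite{BIP21}; see \cite[Section 6]{DKP23}. The class $\PP$ is closed under finite direct products \cite{BIP21}, and under measure equivalence and W$^*$-equivalence \cite{IPR24}. We record two more known properties, with their short proofs.

\begin{lem}\label{ppbasic}
Let $\G\in\PP$.
\begin{enumerate}
\item If $\G$ is icc, then $L(\G)$ does not have property Gamma.
\item If $\G=\G_1\times\G_2$ with $\G_1$ infinite, then $\G_1\in\PP$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Otherwise, by \cite{Ef75}, $\G$ has a conjugation invariant mean that vanishes on finite sets. For $f\in\Sm(\G)$, the functions $g\mapsto f(s^{-1}g)$ and $g\mapsto f(s^{-1}gs)$ differ by an element of $c_0(\G)$. So the mean is left invariant on $\Sm(\G)$.

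(2) A left invariant state $\nu$ on $\Sm(\G_1)$ vanishes on $c_0(\G_1)$. For $f\in\Sm(\G)$ and $h\in\G_2$, the restriction of $h\cdot f-f$ to $\G_1$ lies in $c_0(\G_1)$. Hence $f\mapsto\nu(f|_{\G_1})$ would be a left invariant state on $\Sm(\G)$.
\end{proof}

We will use proper proximality in the following quantitative form.

\begin{prop}\label{paradox}
Let $\G\in\PP$ and $\eta>0$. There are $s_1,\dots,s_N\in\G$, not necessarily distinct, and $f_1,\dots,f_N\in\Sm(\G)$ with $0\leq f_i\leq1$, such that
\begin{equation}\label{small}
\Big\|\sum_{i=1}^Nf_i\Big\|+\Big\|\sum_{i=1}^Ns_i^{-1}\cdot(1-f_i)\Big\|\leq\eta N.
\end{equation}
Consequently, the operators $A_i=f_iu_{s_i}$ and $B_i=(1-f_i)u_{s_i}$ satisfy
\begin{equation}\label{AB}
u_{s_i}=A_i+B_i,\qquad\Big\|\sum_iA_iA_i^*\Big\|\leq\eta N,\qquad\Big\|\sum_iB_i^*B_i\Big\|\leq\eta N.
\end{equation}
\end{prop}

\begin{proof}
Write $\Sm(\G)=C(Z)$. All measures below are Radon probability measures on $Z$. None of them is $\G$-invariant, so by weak$^*$ compactness there are a finite symmetric set $F\ni e$ and $\delta>0$ such that $\max_{s\in F}\|s\nu-\nu\|\geq\delta$ for every $\nu$.

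Let $\lambda$ be quasi-invariant, with Koopman representation $\kappa$ on $L^2(Z,\lambda)$. Applying the previous inequality to $\nu=|\xi|^2\lambda$ gives $\max_{s\in F}\|\kappa(s)\xi-\xi\|\geq\delta/2$ for every unit vector $\xi$. By uniform convexity, $\|\,|F|^{-1}\sum_{s\in F}\kappa(s)\|\leq\rho$ for some $\rho<1$ that does not depend on $\lambda$. Choose $l$ with $\rho^l<\eta$. Let $s_1,\dots,s_N$, where $N=|F|^l$, be the products of $l$ elements of $F$, listed with multiplicity. Then $\|\sum_i\kappa(s_i)\|\leq\rho^lN$.

Given measures $\nu,\nu'$, choose a quasi-invariant $\lambda$ with $\nu=h\lambda$ and $\nu'=h'\lambda$. Since $\min(a,b)\leq\sqrt{ab}$,
\[
\sum_i\|\nu\wedge s_i\nu'\|\leq\sum_i\big\langle\kappa(s_i)\sqrt{h'},\sqrt h\big\rangle\leq\rho^lN.
\]
The left side is the infimum of
\[
\Psi(f,\nu,\nu')=\sum_i\big[\nu(f_i)+\nu'(s_i^{-1}\cdot(1-f_i))\big]
\]
over all tuples $f=(f_i)$ in $C(Z)$ with $0\leq f_i\leq1$. The function $\Psi$ is affine in $f$, and it is affine and weak$^*$ continuous on the compact convex set of pairs $(\nu,\nu')$. By the minimax theorem, some $f$ satisfies $\sup_{\nu,\nu'}\Psi(f,\nu,\nu')\leq\eta N$. This is \eqref{small}.

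Finally, $A_iA_i^*=f_i^2\leq f_i$ and $B_i^*B_i=s_i^{-1}\cdot(1-f_i)^2\leq s_i^{-1}\cdot(1-f_i)$, which gives \eqref{AB}.
\end{proof}

\section{The class $\WA\cap\PP$}\label{sec:class}

We justify the list in the introduction, which is not needed for the proofs. Weak amenability of the groups in a) and b) was recalled in Section~\ref{sec:wa}.

The groups in a) are those acting properly and cocompactly on a CAT(0) cube complex with no finite orbit in its visual compactification. They are properly proximal by a theorem of Horbez, Huang and L\'ecureux \cite{HHL23}.

For b), let $\G<G_1\times\dots\times G_n$ have nonelementary projections. Then $\G$ preserves no probability measure on any of the Gromov boundaries $\partial G_i$. Every sequence tending to infinity in $\G$ has a subsequence that, for some $i$, contracts all diffuse measures on $\partial G_i$ to a single point. This verifies the original definition of proper proximality in \cite{BIP21}.

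For c), acylindrically hyperbolic groups are properly proximal by \cite{OTY26}. Exact groups with positive first $\ell^2$-Betti number are properly proximal by \cite{Di24}, and weakly amenable groups are exact \cite[Chapter 12]{BO08}. Item d) follows from the permanence properties stated above.

\section{Slices of Operators That Are Small at Infinity}

Throughout this section $M=L(\G)=P\bo Q$, so that $\ell^2(\G)=L^2(P)\otimes L^2(Q)$. No assumption is made on $\G$. Let $\mathcal S$ be the algebra of operators on $\ell^2(\G)$ that commute with every $R_{u_k}$, $k\in\G$, modulo compact operators. It contains $M$ and $\Sm(\G)$.

\begin{notation}
For $z\in Q$ define $W_z:L^2(P)\to L^2(M)$ by $W_z(\xi)=\xi\otimes z$. For $S\in\mathbb B(L^2(M))$ and $z,z'\in Q$, the corresponding \emph{slice} of $S$ is
\[
S_{z,z'}=(W_z^*SW_{z'})\otimes1\in\mathbb B\big(L^2(P)\otimes L^2(Q)\big)=\mathbb B(\ell^2(\G)).
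\]
\end{notation}

For $x\in M$, a computation on elementary tensors gives
\begin{equation}\label{slicex}
x_{z,1}=E_P(xz^*)\in P.
\end{equation}
Let $z_1,\dots,z_r\in Q$ be orthonormal in $L^2(Q)$. Then $z_1^*,\dots,z_r^*$ are orthonormal too, so $\sum_jW_{z_j}W_{z_j}^*\leq1$ and $\sum_jW_{z_j^*}W_{z_j^*}^*\leq1$. Therefore
\begin{equation}\label{slicerc}
\sum_j(S_{z_j,1})^*S_{z_j,1}\leq(S^*S)_{1,1},\qquad\sum_jS_{1,z_j^*}(S_{1,z_j^*})^*\leq(SS^*)_{1,1}.
\end{equation}
Thus the slices $S_{z,1}$ are adapted to column estimates, and the slices $S_{1,z^*}$ to row estimates. We will see that for $S\in\mathcal S$ the two agree far away from $Q$.

To make this precise, fix a $\|\cdot\|_2$-dense sequence $(a_l)_{l\geq1}$ in $(P)_1$ and put
\[
\psi(g)=\sum_{l\geq1}2^{-l}\|E_Q(a_lu_g)\|_2^2,\qquad g\in\G.
\]
If $\psi(g_n)\to0$, then $\|E_Q(au_{g_n})\|_2\to0$ for all $a\in P$. It follows that
\begin{equation}\label{escape}
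\|(K\otimes1)(u_{g_n})\|\to0
\end{equation}
for every compact operator $K$ from $L^2(P)$ to a Hilbert space.

\begin{definition}
A function $d\in\ell^\infty(\G)$ is \emph{negligible} if $d(g_n)\to0$ whenever $\psi(g_n)\to0$.
\end{definition}

\begin{lem}\label{diagonals}
Let $S\in\mathcal S$ and $z\in Q$, and put $T=S_{1,z^*}$ and $T'=S_{z,1}$. For all $t,k\in\G$, the functions
\[
d_t^T-d_t^{T'}\qquad\text{and}\qquad g\mapsto d_t^T(gk)-d_t^T(g)
\]
are negligible.
\end{lem}

\begin{proof}
We work in $\mathcal M=M\bo Q$ and write $\tilde S=S\otimes1$, an operator on $L^2(\mathcal M)$.

\smallskip
\emph{Claim.} Let $(v_n)$ and $(w_n)$ be sequences in $\mathcal M$ that are bounded in operator norm. Suppose that $\|(K\otimes1)(v_n)\|_2\to0$ for every compact operator $K$ on $L^2(M)$. Then for all $a\in\mathcal M$,
\begin{equation}\label{claim}
\langle\tilde S(v_na),w_n\rangle-\langle\tilde S(v_n),w_na^*\rangle\longrightarrow0.
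\end{equation}

Indeed, for $a=u_h\otimes q$ with $h\in\G$ and $q\in Q$, the difference equals $\langle([S,R_{u_h}]\otimes R_q)(v_n),w_n\rangle$. This tends to $0$ because $[S,R_{u_h}]$ is compact. Both terms in \eqref{claim} are linear in $a$ and bounded by $\|S\|\,\|v_n\|\,\|w_n\|\,\|a\|_2$. The claim follows by density.

\smallskip
Let $\iota:M\to\mathcal M$ be the trace preserving $*$-homomorphism given by $\iota(pq)=p\otimes q$ for $p\in P$ and $q\in Q$. For $b\in Q$ write $\tilde b=b\otimes1$, so that $\tilde b$ lies in the first leg of $\mathcal M$ and commutes with $\iota(M)$. We have $(W_b\otimes1)(x)=\iota(x)\tilde b$ for $x\in M$. Hence
\[
d_t^T(g)=\langle\tilde S(\iota(u_g)\tilde z^*),\iota(u_{tg})\rangle,\qquad d_t^{T'}(g)=\langle\tilde S(\iota(u_g)),\iota(u_{tg})\tilde z\rangle.
\]

Suppose that $\psi(g_n)\to0$. If $K$ is compact on $L^2(M)$, then $KW_b$ is compact. So by \eqref{escape} the sequence $v_n=\iota(u_{g_n})\tilde b$ satisfies the hypothesis of the claim, for every $b\in Q$. Taking $v_n=\iota(u_{g_n})$, $w_n=\iota(u_{tg_n})$ and $a=\tilde z^*$, we get $d_t^T(g_n)-d_t^{T'}(g_n)\to0$.

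Since $\tilde z^*$ commutes with $\iota(u_k)$, we also have
\[
d_t^T(g_nk)=\big\langle\tilde S\big(\iota(u_{g_n})\tilde z^*\iota(u_k)\big),\iota(u_{tg_n})\iota(u_k)\big\rangle.
\]
The claim with $v_n=\iota(u_{g_n})\tilde z^*$, $w_n=\iota(u_{tg_n})\iota(u_k)$ and $a=\iota(u_k)$ gives $d_t^T(g_nk)-d_t^T(g_n)\to0$.
\end{proof}

Lemma~\ref{diagonals} concerns one diagonal at a time. It gives no control of $T$ on a vector with large Fourier support, to which infinitely many diagonals contribute. We gain such control after applying a finitely supported Schur multiplier.

\begin{prop}\label{commute}
Let $y_n\in\U(M)$ satisfy
\begin{equation}\label{far}
\sum_{g\in\G}|\hat y_n(g)|^2\psi(g)\longrightarrow0.
\end{equation}
Let $S,z,T,T'$ be as in Lemma~\ref{diagonals}, and let $\Phi=\Phi_\varphi$ with $\varphi$ finitely supported. Then for every $x\in M$,
\[
\langle\Phi(T')(y_n),y_nx\rangle-\langle\Phi(T)(y_nx^*),y_n\rangle\longrightarrow0.
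\]
\end{prop}

\begin{proof}
Let $d$ be negligible and $\ve>0$. There is $\delta>0$ such that $|d(g)|\leq\ve$ whenever $\psi(g)\leq\delta$. By \eqref{far}, the probability measures $|\hat y_n|^2$ give mass tending to $0$ to the set $\{\psi>\delta\}$. As $\ve$ is arbitrary,
\begin{equation}\label{neg}
\|d(y_n)\|_2^2=\sum_g|d(g)|^2|\hat y_n(g)|^2\longrightarrow0.
\end{equation}
The sum in \eqref{schur} is finite. Hence \eqref{neg} and Lemma~\ref{diagonals} give
\begin{equation}\label{TT}
\|\Phi(T')(y_n)-\Phi(T)(y_n)\|_2\leq\sum_t|\varphi(t)|\,\|(d_t^{T'}-d_t^T)(y_n)\|_2\longrightarrow0.
\end{equation}
In the same way, for $k\in\G$,
\[
\|\Phi(T)(y_nu_k)-\Phi(T)(y_n)u_k\|_2\leq\sum_t|\varphi(t)|\Big(\sum_g|d_t^T(gk)-d_t^T(g)|^2|\hat y_n(g)|^2\Big)^{1/2}\longrightarrow0.
\]
Therefore
\[
\langle\Phi(T)(y_n),y_nx\rangle-\langle\Phi(T)(y_nx^*),y_n\rangle\longrightarrow0
\]
when $x=u_k^*$. Both terms are conjugate linear in $x$, and since $y_n$ is unitary they are bounded by $\|\Phi(T)\|\,\|x\|_2$. So the convergence holds for all $x\in M$. Together with \eqref{TT}, this proves the proposition.
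\end{proof}

\section{Primeness Results for von Neumann Algebras of Groups in $\WA\cap\PP$}

\begin{proof}[Proof of Theorem~\ref{B}]
Suppose that $\Delta(Q)\not\preceq_{M\bo M}M\bo Q$. By Theorem~\ref{popa} there are $y_n\in\U(Q)$ such that, for every $a\in P$,
\[
\sum_g|\hat y_n(g)|^2\|E_Q(au_g)\|_2^2=\|E_{M\bo Q}((1\otimes a)\Delta(y_n))\|_2^2\longrightarrow0.
\]
By dominated convergence, $(y_n)$ satisfies \eqref{far}.

Let $C$ be the constant in Definition~\ref{wa}, and fix $\eta>0$ with $4C\sqrt\eta<1$. Take $s_i,A_i,B_i$, for $1\leq i\leq N$, as in Proposition~\ref{paradox}. Note that $A_i\in\mathcal S$.

Let $(z_j)_{j\geq1}$ be an orthonormal basis of $L^2(Q)$ consisting of elements of $Q$, and put $x_{ij}=E_P(u_{s_i}z_j^*)\in P$. Then $\sum_j\|x_{ij}\|_2^2=1$ for each $i$. Choose $r$ such that
\begin{equation}\label{mass}
\frac N2<\sum_{i\leq N,\,j\leq r}\|x_{ij}\|_2^2\leq N.
\end{equation}
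From now on, all sums run over $i\leq N$ and $j\leq r$. By weak amenability there is a finitely supported $\varphi$ such that $\Phi=\Phi_\varphi$ satisfies $\|\Phi\|_{cb}\leq C$ and
\begin{equation}\label{lower}
\Big|\sum_{i,j}\langle\Phi(x_{ij}),x_{ij}\rangle\Big|>\frac N2.
\end{equation}

Consider the slices
\[
\alpha_{ij}=(A_i)_{1,z_j^*},\qquad\alpha'_{ij}=(A_i)_{z_j,1},\qquad\beta_{ij}=(B_i)_{z_j,1}.
\]
By \eqref{AB} and \eqref{slicex} we have $x_{ij}=\alpha'_{ij}+\beta_{ij}$. By \eqref{AB}, \eqref{slicerc} and \eqref{rc},
\begin{equation}\label{bounds}
\Big\|\sum_{i,j}\Phi(\alpha_{ij})\Phi(\alpha_{ij})^*\Big\|\leq C^2\eta N,\qquad\Big\|\sum_{i,j}\Phi(\beta_{ij})^*\Phi(\beta_{ij})\Big\|\leq C^2\eta N.
\end{equation}

The element $\Phi(x_{ij})$ lies in $M$, and $y_n$ is a unitary commuting with $x_{ij}\in P$. Hence, for every $n$,
\begin{equation}\label{split}
\begin{split}
\langle\Phi(x_{ij}),x_{ij}\rangle&=\langle\Phi(x_{ij})y_n,x_{ij}y_n\rangle\\
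&=\langle\Phi(\alpha'_{ij})(y_n),y_nx_{ij}\rangle+\langle\Phi(\beta_{ij})(y_n),y_nx_{ij}\rangle.
\end{split}
\end{equation}
For the second term, the Cauchy--Schwarz inequality with \eqref{mass} and \eqref{bounds} gives
\[
\Big|\sum_{i,j}\langle\Phi(\beta_{ij})(y_n),y_nx_{ij}\rangle\Big|\leq\Big(\sum_{i,j}\|\Phi(\beta_{ij})(y_n)\|_2^2\Big)^{1/2}\sqrt N\leq C\sqrt\eta\,N.
\]
For the first term, Proposition~\ref{commute} gives, as $n\to\infty$,
\[
\sum_{i,j}\langle\Phi(\alpha'_{ij})(y_n),y_nx_{ij}\rangle=\sum_{i,j}\langle y_nx_{ij}^*,\Phi(\alpha_{ij})^*(y_n)\rangle+o(1).
\]
By \eqref{mass} and \eqref{bounds}, the sum on the right has absolute value at most
\[
\sqrt N\Big(\sum_{i,j}\|\Phi(\alpha_{ij})^*(y_n)\|_2^2\Big)^{1/2}\leq C\sqrt\eta\,N.
\]
Summing \eqref{split} and letting $n\to\infty$, we obtain
\[
\Big|\sum_{i,j}\langle\Phi(x_{ij}),x_{ij}\rangle\Big|\leq2C\sqrt\eta\,N<\frac N2.
\]
This contradicts \eqref{lower}.
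\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Put $M=L(\G)$. By Lemma~\ref{ppbasic}(1), $M$ does not have property Gamma. Central sequences of $P_i$ are central in $M$, so neither $P_1$ nor $P_2$ has property Gamma.

Theorem~\ref{B} gives $\Delta(P_i)\preceq_{M\bo M}M\bo P_i$ for $i=1,2$. By Proposition~\ref{transfer} there are subgroups $\Sigma_i<\G$ with $P_i\preceq^s_ML(\Sigma_i)$ and $L(\Sigma_i)\preceq^s_MP_i$. Theorem~\ref{dhi} now yields the required decompositions.

For the last assertion, note that nontrivial direct factors of an icc group are infinite and icc, so their von Neumann algebras are II$_1$ factors.
\end{proof}

\subsection{Further results}
Theorem~\ref{A} extends to any finite number of tensor factors.

\begin{theorem}\label{many}
Let $\G\in\WA\cap\PP$ be icc, and suppose that $L(\G)\cong P_1\bo\cdots\bo P_m$ for {\rm II}$_1$ factors $P_j$. Then $\G=H_1\times\dots\times H_m$ with $L(H_j)\cong P_j^{t_j}$, where $t_1\cdots t_m=1$.
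\end{theorem}

\begin{proof}
We use induction on $m$, the case $m=1$ being trivial. Theorem~\ref{A} gives $\G=H_1\times H'$ with $L(H_1)\cong P_1^t$ and $L(H')\cong P_2^{1/t}\bo P_3\bo\cdots\bo P_m$. The group $H'$ is icc and weakly amenable, and it is properly proximal by Lemma~\ref{ppbasic}(2). So the induction hypothesis applies to it.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
The group $\G$ is icc and belongs to $\WA\cap\PP$.

(1) The group $\Lambda$ is icc because $L(\Lambda)$ is a factor, and it belongs to $\WA\cap\PP$ by W$^*$-invariance. Apply Theorem~\ref{many} to $L(\Lambda)\cong L(\G_1)\bo\cdots\bo L(\G_n)$.

(2) Let $\G=H_1\times\dots\times H_m$ be given by Theorem~\ref{many}. As $\G$ has trivial center, $\G_i$ is the centralizer of $\prod_{l\neq i}\G_l$. A centralizer in $H_1\times\dots\times H_m$ is the product of its intersections with the $H_j$. Since $\G_i$ is directly indecomposable, it lies in a single $H_j$. Put $I_j=\{i:\G_i\subset H_j\}$. Then $H_j=\prod_{i\in I_j}\G_i$, which proves the first assertion. The second follows because primeness is invariant under amplification.
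\end{proof}

Weak amenability was used only to find the multiplier $\Phi$. Proper proximality was used to find the decomposition \eqref{AB} and to exclude property Gamma. We expect that both hypotheses can be weakened considerably.

\begin{conj}
The conclusion of Theorem~\ref{A} holds for every icc group that is not inner amenable.
\end{conj}

By Proposition~\ref{transfer} and Theorem~\ref{dhi}, it would be enough to prove the conclusion of Theorem~\ref{B} for these groups.

\end{document}
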